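# Uniform asymptotics of Hurwitz numbers from the Toda equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pandharipande's Toda equation determines the connected Hurwitz numbers $H_{g,d}$ by a nonlinear recursion. We solve this recursion asymptotically. We obtain an elementary formula for $H_{g,d}$ with relative error $O(1/g)$, and a complete expansion in powers of $1/g$, both uniform over all degrees $d\ge2$. Asymptotic equivalents were previously known for bounded genus and for genus above $\frac12d\log d$. The case of genus proportional to degree answers a question of Chapuy, Louf and Walsh.

## 1. Introduction

Throughout, $r=2g+2d-2$. The Hurwitz number $H_{g,d}$ is the weighted number of connected degree $d$, genus $g$ covers of $\mathbf P^1$ simply branched over $r$ given points. Equivalently, $d!\,H_{g,d}$ counts the transitive $r$-tuples of transpositions in $S_d$ with product $1$.

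Pandharipande [P] identified $H_{g,d}$ with a descendent invariant of $\mathbf P^1$. From the then conjectural Toda equation of $\mathbf P^1$ he derived, as his Theorem 3, that $H(y)=\sum_{g,d}\lambda^{2g-2}e^{dy}H_{g,d}/r!$ satisfies

$$\exp\big(H(y+\lambda)+H(y-\lambda)-2H(y)\big)=\lambda^2e^{-y}H_{yy}.\tag{1}$$

Okounkov [O] proved (1), and Okounkov and Pandharipande [OP] proved the full Toda conjecture. Equation (1) determines every $H_{g,d}$ recursively. We strengthen this to an explicit asymptotic determination, uniform in the degree.

### Previous results

* **Fixed degree.** Hurwitz's formula [Hu] gives
$$H_{g,d}\sim\frac{2}{d!^2}\binom d2^{r}\qquad(g\to\infty);\tag{2}$$
see Dubrovin, Yang and Zagier [DYZ]. Refinements and generalisations at fixed degree are in [Y, ALR, Li].
* **Fixed genus.** Here $H_{g,d}/r!\sim k_g\,d^{(5g-7)/2}e^d$ as $d\to\infty$, with constants $k_g$ governed by Painlevé I; see [DYZ].
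* **Very high genus.** Louf and Teyssier [LT] proved (2), and its analogue for all double Hurwitz numbers, when $d\to\infty$ and $2g/d-\log d\to\infty$.
* **Linear regime.** Chapuy, Louf and Walsh [CLW] estimated the *disconnected* numbers up to a factor $e^{o(d)}$ when $r\asymp d$. They asked for an estimate of that precision for the connected numbers, analogous to the theorem of Budzinski and Louf [BuL] on triangulations.

Bivariate equivalents are also known for some one-face and one-part models, which satisfy linear recurrences [EFLW, BaL]. Mariño, Schiappa and Weiss [MSW] gave an instanton prediction for the large $g$ behaviour of the genus $g$ part of $H$, summed over $d$.

### New results

Put
$$\kappa(x)=x\coth x,\qquad \tau(x)=\frac{x^2}{\sinh^2x},\qquad \mu=\kappa+\tau-2,\qquad v=x\mu'=\kappa+\tau-2\kappa\tau .$$
The function $\mu$ is an increasing bijection of $(0,\infty)$ (see §2). For $g\ge1$ and $d\ge2$, define $\xi>0$ by
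$$\mu(\xi)=\frac{2g}{d-1},$$
and set
$$\boxed{\ \mathcal M_{g,d}=\frac{r!}{d!^2}\Big(\frac d{2\xi}\Big)^{r}(2\sinh\xi)^{2d-1}e^{-d\xi\coth\xi}\sqrt{\frac{2\,(1-\tau(\xi))}{\pi(d-1)\,v(\xi)}}\ }$$

**Theorem A.** *There is an absolute constant $C$ such that*
$$\Big|\frac{H_{g,d}}{\mathcal M_{g,d}}-1\Big|\le\frac Cg\qquad\text{for all } g\ge1,\ d\ge2 .$$
*More precisely, there are bounded real-analytic functions $E_1,E_2,\dots$ on $(0,\infty)$ such that, for every $K\ge1$,*
$$H_{g,d}=\mathcal M_{g,d}\Big(1+\sum_{k=1}^{K-1}\frac{E_k(\xi)}{g^k}+O_K(g^{-K})\Big)$$
*uniformly in $g\ge1$ and $d\ge2$.*

The theorem gives an equivalent whenever $g\to\infty$, however $d$ behaves. For bounded $g$ it does not give an equivalent, but that is the known case. As an illustration, $H_{2,3}=364$ and $\mathcal M_{2,3}\approx369$, while $H_{2,5}=131670000$ and $\mathcal M_{2,5}\approx1.33\cdot10^8$.

**Corollary.**

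**(a) Linear genus.** *Let $g/d$ stay in a compact subset of $(0,\infty)$. Define $\zeta$ by $\mu(\zeta)=2g/d$, and evaluate $\kappa,\tau,v$ at $\zeta$. Then*
$$\frac{H_{g,d}}{r!}=\zeta\sqrt{\frac{2\tau(1-\tau)}{\pi^3v}}\ d^{-7/2}\Big(\frac d{2\zeta}\Big)^{2g}\Big(\frac{e^{2-\kappa}}{\tau}\Big)^d\big(1+O(1/d)\big).$$

**(b) Threshold for Hurwitz's asymptotics.** *If $d\ge 2$ and $g/d\to\infty$, then*
$$H_{g,d}=\frac2{d!^2}\binom d2^r\exp\Big(-(2+o(1))\,r\,e^{-2r/(d-1)}+o(1)\Big).$$
*In particular, if $d\to\infty$ and $r=\frac d2(\log d+\log\log d+t+o(1))$, the last factor tends to $\exp(-e^{-t})$.*

**(c) Low genus.** *If $g\to\infty$ and $g=o(\sqrt d)$, then*
$$\frac{H_{g,d}}{r!}\sim\frac{\sqrt{15}}{2\pi^{3/2}}\Big(\frac e{720g}\Big)^{g/2}d^{(5g-7)/2}e^d\exp\Big(-\frac{4\sqrt5}{21}\,\frac{g^{3/2}}{d^{1/2}}\Big).$$

Part (a) answers the question of [CLW], with $1+O(1/d)$ in place of $e^{o(d)}$. Part (b) puts the threshold for (2) at $g\sim\frac14d\log d$, half the genus required in [LT]. Part (c) shows that the fixed-genus form breaks down at $g\asymp d^{1/3}$.

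### Method

We sum over the genus and use the quadratic form of (1) found in [DYZ]. Dividing by an explicit approximate solution turns it into a slowly varying renewal equation. The strategy of guessing an approximation and checking it through a random walk is used for linear recurrences in [EFLW]. The principle that extreme terms dominate a rapidly growing convolution is classical [Be].

Three further steps are needed here. An a priori bound controls the nonlinearity (§3). A stability estimate handles complex, nearly critical renewal weights (§5). Finally, the multiplicative constant is identified by letting $d\to\infty$ at fixed $\lambda$, where the trivial representation of $S_d$ dominates (§6).

Beyond standard analysis, we use only (1) and Frobenius's character formula.

## 2. Set-up

The letters $C,c$ denote positive constants that may change from line to line. They never depend on $g,d,n,j,x,z$ unless this is indicated.

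### Elementary functions

For $\operatorname{Re}x>0$ let
$$w=1/\tau,\qquad u=\log w,\qquad h(s)=s+e^{-s}-1,\qquad f=h(u)=u+\tau-1,$$
$$\Psi(x)=\int_0^1f(tx)\,dt=u+1-\kappa .$$
The last identity, and $x\Psi'=\mu$, follow from $xu'=2(\kappa-1)$ and $x\kappa'=\kappa-\tau$. Put
$$\gamma(x)=\min(|x|^4,|x|),\qquad \ell(x)=\min(\gamma(x),1).$$

Near $0$ we have $u=x^2/3+O(x^4)$ and $f=x^4/18+O(x^6)$. For $|\arg x|\le\pi/4$ and $|x|\ge1/2$,
$$u=2x-2\log(2x)+O(e^{-c|x|}),\qquad f=u-1+O(e^{-c|x|}).\tag{3}$$

On the positive axis, $u$, $f$ and $\Psi$ are increasing and convex, and they vanish at $0$. Hence $v\ge\mu\ge\Psi>0$ there, and $f\asymp\Psi\asymp\mu\asymp v\asymp\gamma$.

For $|\arg x|\le\pi/4$ we have $|xu'(x)|\le Cu(|x|)$ and $|xf'(x)|\le Cf(|x|)$. Integrating along arcs gives a sector $\Sigma=\{x\ne0:|\arg x|<\psi_0\}$, with $\psi_0\le\pi/4$, in which
$$\operatorname{Re}u(x)\ge\tfrac34u(|x|),\qquad \operatorname{Re}f(x)\ge\tfrac34f(|x|).\tag{4}$$
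In $\Sigma$ we therefore have $|\tau|<1$ and $|1-\tau|\asymp\sqrt\ell$.

**All estimates in $\Sigma$ are meant uniformly on each smaller sector $|\arg x|\le\psi'<\psi_0$.** Estimates for holomorphic functions may thus be differentiated by Cauchy's formula. We often use
$$\sum_{j\ge1}j^{a-1}e^{-cj\gamma}\le C_a\,\gamma^{-a}e^{-c\gamma/2}\qquad(a>0).\tag{5}$$

### Borel weights

Write $n!=\sigma_n\sqrt{2\pi n}\,(n/e)^n$, and let
$$\beta_j=\frac{j^{j-1}e^{-j}}{j!}=\frac{j^{-3/2}}{\sqrt{2\pi}\,\sigma_j}.$$
The tree function $T(q)=\sum j^{j-1}q^j/j!$ satisfies $T(te^{-t})=t$ for $0\le t\le1$. Hence
$$\sum_j\beta_je^{-jh(s)}=e^{-s}\qquad(s\ge0).\tag{6}$$
Define $p_j(x)=\beta_je^{u-jf}=\frac{j^{j-1}}{j!}\tau^{j-1}e^{-j\tau}$. Differentiating (6) and continuing analytically, we get in $\Sigma$
$$\sum p_j=1,\qquad\sum jp_j=\frac1{1-\tau},\qquad\sum j^2p_j=\frac1{(1-\tau)^3}.\tag{7}$$

### The recursion

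Set $\lambda=2z$ and
$$a_d(z)=d^2\sum_{g\ge0}\frac{H_{g,d}}{r!}(2z)^{2g}.$$
With $q=e^y$, equation (1) reads $\sum a_dq^{d-1}=\exp\sum w(dz)a_dq^d$. Applying $q\partial_q$ gives
$$a_1=1,\qquad(d-1)a_d=\sum_{k=1}^{d-1}k\,w(kz)\,a_ka_{d-k}.\tag{8}$$
So $a_d$ is even and entire, with nonnegative coefficients, and $a_d(0)=e^d\beta_d$. Put $y_d=a_d/a_d(0)$.

Let $A=\frac{x}{\sinh x}\sqrt{1-\tau}$ and $B=2e^{-\kappa}\sqrt{1-\tau}\,\sinh x$. Note that $|B|\asymp\sqrt\ell$ in $\Sigma$. For $x=dz\in\Sigma$ define
$$W_d(z)=\frac{d^2(2z)^{2-2d}}{d!^2}(2\sinh x)^{2d-1}e^{-d\kappa(x)}\sqrt{1-\tau(x)}.\tag{9}$$
Two equivalent forms are
$$W_d=\frac{z}{\pi\sigma_d^2}A(x)\,e^{d+d\Psi(x)}=\frac{d^{2d}e^{1-d}}{d!^2}B(x)\,e^{(d-1)\Psi(x)}.\tag{10}$$
In particular,
$$|W_d|/a_d(0)\asymp\sqrt{d\,\ell(x)}\;\big|e^{(d-1)\Psi(x)}\big|.\tag{11}$$

Write $\gamma_n=\gamma(nz)$, $\ell_n=\ell(nz)$ and
$$G_n=n\gamma_n=\min(n^5|z|^4,\ n^2|z|).$$
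For $n\le d$ we have $(n/d)^5G_d\le G_n\le(n/d)^2G_d$.

Theorem A will follow from the next result.

**Theorem B.** *There are holomorphic functions $\chi_k$ on $\Sigma$, real on the positive axis, with $\chi_k=O_k(\gamma^{-k}e^{-c_k\gamma})$, such that for every $K\ge1$*
$$\frac{a_d(z)}{W_d(z)}=1+\sum_{k=1}^{K-1}\frac{\chi_k(dz)}{d^k}+O_K(G_d^{-K})\qquad(d\ge1,\ z\in\Sigma).$$

## 3. An a priori bound

**Lemma 1.** *Let $0<\theta\le1$ and $\alpha>\theta$. Suppose $z\in\mathbb C\setminus\{0\}$ satisfies $|w(kz)|\le w(k|z|)^\theta$ for all $k\ge1$. Then*
$$|y_d(z)|\le C_{\theta,\alpha}\exp\big(\alpha(d-1)\Psi(d|z|)\big)\qquad(d\ge1).$$
*For $\theta=1$ the hypothesis holds for every $z$.*

*Proof.* The last assertion holds because $w$ has nonnegative Taylor coefficients.

Write $u_k=u(k|z|)$, $f_k=f(k|z|)$ and $x=d|z|$. Let $\epsilon_{d,j}=1$ for $j<d/2$, and $\epsilon_{d,d/2}=\frac12$. Pairing $k$ with $d-k$ in (8) gives, for $d\ge2$,
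$$|y_d|\le e^{\theta u_{d-1}}\sum_{j\le d/2}q_j|y_j||y_{d-j}|,\qquad q_j=\epsilon_{d,j}\frac d{d-1}\frac{\beta_j\beta_{d-j}}{\beta_d}.$$
By (8) at $z=0$, we have $\sum q_j=1$. By Stirling's formula, $cj^{-3/2}\le q_j\le\beta_j(1+Cj/d)$.

Fix $\alpha'\in(\theta,\alpha)$. We shall choose large constants $x_1,N,b$, in this order. Put $D=(N/|z|^4)^{1/5}$ and
$$\phi_k=\alpha'f_k+b|z|^2\min(k,D)^{3/2},\qquad\Phi_d=\sum_{k=0}^{d-1}\phi_k .$$
We claim that $|y_d|\le e^{\Phi_d}$. This holds for $d=1$. By induction it suffices to prove
$$\sum_{j\le d/2}q_je^{-\Delta_j}\le e^{-\theta u_{d-1}},\qquad\Delta_j:=\Phi_d-\Phi_j-\Phi_{d-j}=\sum_{i=0}^{j-1}(\phi_{d-j+i}-\phi_i).\tag{12}$$

*Case 1: $x\ge x_1$.* Since $\phi_k$ increases and $\phi_0=0$, we have $\Delta_j\ge\phi_{d-1}\ge\alpha'f_{d-1}$. Since $f/u\to1$ at infinity, this is at least $\theta u_{d-1}$ if $x_1$ is large.

*Case 2: $x<x_1$ and $dx^4\ge N$.* Convexity of $f$ gives $\Delta_j\ge\alpha'jf_{d-j}$. Also $f_{d-j}\ge\max(c,1-Cj/d)f_d$ and $f_d\asymp x^4$. So the sum in (12) is at most
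$$\sum_j\beta_je^{-\alpha'jf_d}+\frac Cd\sum_jj^{-1/2}(1+jf_d)e^{-cjf_d}\le\sum_j\beta_je^{-\alpha'jf_d}+\frac{Cx^2}N .$$
Let $\alpha''=\min(\alpha',\sqrt{\alpha'})$, so that $\alpha''>\theta$. Since $h(s)/s$ increases and $h(s)/s^2$ decreases, $\alpha'h(s)\ge h(\alpha''s)$. By (6), the remaining sum is at most $e^{-\alpha''u_d}$. Finally, $e^{-\theta u_d}-e^{-\alpha''u_d}\ge cx^2$ for $x<x_1$. So (12) holds if $N$ is large.

*Case 3: $x<x_1$ and $dx^4<N$.* Now $d<D$. Convexity of $k^{3/2}$ gives $\Delta_j\ge j\omega$, where
$$\omega=b|z|^2(d/2)^{3/2}=\frac{bx^2}{\sqrt{8d}}.$$
If $\omega\ge x^2$, then (12) follows from $u_d\le x^2/3$. Otherwise $d>b^2/8$, so $x^4\le8N/b^2$. Then
$$1-\sum q_je^{-j\omega}\ge c\sum_{j\le d/2}j^{-3/2}\min(1,j\omega)\ge c\min(1,\sqrt\omega,\omega\sqrt d)\ge cx^2\min\Big(\frac b{\sqrt N},\frac{\sqrt b}{N^{1/4}},b\Big).$$
For large $b$ this is at least $x^2$, and (12) follows. The claim is proved.

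It remains to bound $\Phi_d$ for $d\ge2$. The $k$th order statistic of $d-1$ uniform points of $[0,1]$ has mean $k/d$. Jensen's inequality therefore gives $\sum_{k<d}f_k\le(d-1)\Psi(x)$.

The other part of $\Phi_d$ is at most $Cs$, where $s=d|z|^{4/5}$. Since $(d-1)\Psi(x)\ge cG_d\ge c\min(s^5,s^{5/4})$, we have $Cs\le(\alpha-\alpha')(d-1)\Psi(x)+C'$. ∎

## 4. The renewal equation and its formal solution

Let $z\in\Sigma$ and $R_n=a_n/W_n$. For $n\ge3$ and $1\le j\le n/2$ put
$$P_{n,j}=\epsilon_{n,j}\,\frac{(n-j)w((n-j)z)+jw(jz)}{n-1}\;a_j\,\frac{W_{n-j}}{W_n},$$
and put $P_{n,j}=0$ for $j>n/2$. For any sequence $Y$ define
$$(\mathcal LY)_n=Y_n-\sum_{j\le n/2}P_{n,j}Y_{n-j}\qquad(n\ge3).$$
Then (8) says that $\mathcal LR=0$.

In this section we treat $n$ and $x=nz$ as the independent variables, and write $\gamma=\gamma(x)$.

**Lemma 2.** *There are holomorphic functions $p_{j,k}$ on $\Sigma$ such that, for all $n\ge3$, $j\ge1$, $k\ge0$ and $K\ge1$,*
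$$|P_{n,j}-\delta_{j1}|\le Cj^{-3/2}e^{-cj\gamma},\qquad|p_{j,k}-\delta_{j1}\delta_{k0}|\le C_k\,j^{k-3/2}e^{-cj\gamma},$$
$$\Big|P_{n,j}-\sum_{k<K}p_{j,k}(x)\,n^{-k}\Big|\le C_K\,(j/n)^Kj^{-3/2}e^{-cj\gamma}.$$
*Moreover, $p_{j,0}=p_j$ and $\sum_jp_{j,1}=0$.*

*Proof.* Let $j\le n/2$, $s=j/n$ and $\bar f(s)=\int_0^1f((1-st)x)\,dt$. By (10),
$$P_{n,j}=\epsilon_{n,j}\,\beta_j\cdot S_{n,j}\cdot y_j(x/n)\cdot e^{-(j-1)\bar f(s)}\cdot Q(s),\tag{13}$$
where $S_{n,j}=\frac n{n-1}(\sigma_n/\sigma_{n-j})^2$ and
$$Q(s)=\big[(1-s)w((1-s)x)+s\,w(sx)\big]\,U(s),\qquad U(s)=\frac{A((1-s)x)}{A(x)}e^{-\bar f(s)}.$$

Say that a factor *has size* $N=N(j,x)$ if it has an expansion in powers of $1/n$, with coefficients holomorphic in $x$, such that for every $k\ge0$:

* the coefficient of $n^{-k}$ is at most $C_kj^k(1+j\gamma)^{C_k}N$ in modulus;
* the remainder after the terms of order less than $k$ is at most $C_k(j/n)^k(1+j\gamma)^{C_k}N$ in modulus.

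Sizes multiply. For a function of $s$, Taylor's theorem reduces these conditions to bounds on its derivatives on $[0,\frac12]$. Put $f_*=f(3|x|/4)\asymp\gamma$. We treat the four factors of (13) in turn.

(i) By Stirling's series, $S_{n,j}$ has size $1$, and $S_{n,j}=1+1/n+O(j/n^2)$.

(ii) By convexity, $\Psi(j|z|)\le\frac12f(|x|/2)\le f_*/3$. Lemma 1 with $\theta=1$ and $\alpha=3/2$ gives
$$y_j(|z|)\le Ce^{(j-1)f_*/2},\qquad y_j(j^{-5/4})\le C.$$
Put $t=|z|j^{5/4}$, so that $t\le(j/n)(1+j\gamma)$. The Taylor coefficients of $y_j$ are nonnegative. Hence its term of degree $k$ is at most $Ct^k$ in modulus. Its terms of degree at least $k$ sum to at most $Ct^k$ if $t\le1$, and to at most $t^ky_j(|z|)$ if $t\ge1$. Thus $y_j(x/n)$ has size $e^{(j-1)f_*/2}$. It has no $1/n$ term.

(iii) By (4) and Jensen's inequality, $\operatorname{Re}\bar f(s)\ge\frac34f_*$. All derivatives of $\bar f$ are $O(\gamma)$. Thus $e^{-(j-1)\bar f(s)}$ has size $e^{-3(j-1)f_*/4}$.

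(iv) For $|x|\le1$, all derivatives of $Q$ are bounded, because $A(x)/x$ is holomorphic and nonzero at $0$. For $|x|\ge1$, (3) gives
$$U(s)=(1-s)(2x)^2e^{-2(1-s)x}\,Q_\infty(s)\big(1+O(e^{-c|x|})\big),$$
where
$$Q_\infty(s)=\exp\Big(1+2\int_0^1\log(1-st)\,dt\Big)=e^{-1}(1-s)^{-2(1-s)/s}.$$
The error term may be differentiated in $s$. Using $w(sx)=\big(\int_0^1\cosh(sxt)\,dt\big)^2$ for the second summand of $Q$, we obtain
$$|\partial_s^k(Q-Q_\infty)|\le C_k|x|^{k+2}\big(e^{-c|x|}+e^{-2(1-2s)\operatorname{Re}x}\big).\tag{14}$$
Thus $Q$ has size $1$.

Altogether, $P_{n,j}/\epsilon_{n,j}$ has size $j^{-3/2}e^{-(j-1)f_*/4}$. Let $p_{j,k}$ be its coefficients. If $j\ge2$ or $|x|\le1$, the exponential absorbs the powers of $1+j\gamma$, and the stated bounds follow for $j<n/2$. For $j\ge n/2$ we have $j\ge2$. The remainder bound then follows from the bounds on $|P_{n,j}|$ and $|p_{j,k}|$, because $j/n\ge\frac12$.

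Now let $j=1$ and $|x|\ge1$. Since $(\sigma_n/\sigma_{n-1})^2=e^2(1-1/n)^{2n-1}$, we have the exact identity $\beta_1S_{n,1}Q_\infty(1/n)=1$. Therefore
$$P_{n,1}-1=\beta_1S_{n,1}\,(Q-Q_\infty)(1/n).$$
As $1/n\le\frac13$, (14) gives the stated bounds in this case too.

Finally, (13) gives $p_{j,0}=p_j$. The logarithmic derivative of $Q(s)e^{-(j-1)\bar f(s)}$ at $s=0$ is
$$-1-xu'+\tau-\frac{xA'}A+\frac j2xf'.$$
Here $f'=(1-\tau)u'$ and $A'/A=-\frac{(1-2\tau)u'}{2(1-\tau)}$. Hence
$$p_{j,1}=p_j\Big[1-j(1-\tau)+\frac{xu'}2\Big(j^2(1-\tau)-\frac j{1-\tau}\Big)\Big].$$
By (7), these sum to zero. ∎

Let $\mathcal E_a$ be the class of holomorphic functions on $\Sigma$ that are real on the positive axis and are $O(\gamma^{-a}e^{-c\gamma})$ for some $c>0$. This class is preserved by $x\partial_x$.

**Lemma 3.** *There are $\chi_k\in\mathcal E_k$, $k\ge1$, such that for every $K\ge1$ the sequence $R^{(K)}_n=1+\sum_{k=1}^{K-1}\chi_k(nz)n^{-k}$ satisfies*
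$$|(\mathcal LR^{(K)})_n|\le C_K\sqrt{\ell_n}\;G_n^{-K-1}.\tag{15}$$

*Proof.* Call a function of $(n,x)$ *admissible of order $m_0$* if there are $e_m\in\mathcal E_{m-1/2}$ such that, for every $M\ge m_0$, it equals
$$\sum_{m_0\le m<M}e_m(x)n^{-m}+O_M\big(n^{-M}\gamma^{1/2-M}e^{-c\gamma}\big).$$
By Lemma 2, (5) and (7), $\mathcal L1=1-\sum_jP_{n,j}$ is admissible of order $2$.

Let $\chi\in\mathcal E_k$ and $Y_n=\chi(nz)n^{-k}$. Then
$$(\mathcal LY)_n=Y_n(\mathcal L1)_n+n^{-k}\sum_{j\le n/2}P_{n,j}\big[\chi(x)-(1-s)^{-k}\chi((1-s)x)\big],\qquad s=j/n.$$
The first term is admissible of order $k+2$.

The bracket vanishes at $s=0$, and its derivatives on $[0,\frac12]$ are $O(\gamma^{-k}e^{-c\gamma})$. By Lemma 2, the $j$th summand has an expansion whose coefficient of $n^{-m}$, for $m\ge1$, is $O(\gamma^{-k}j^{m-3/2}e^{-cj\gamma})$, with corresponding remainder bounds. As in Lemma 2, the remainder bounds persist for $j>n/2$, where the summand is taken to be zero. Summing by (5) and (7), we find that $\mathcal LY$ is admissible of order $k+1$, with leading coefficient
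$$\frac{x\chi'-k\chi}{1-\tau}.$$

Suppose inductively that $\mathcal LR^{(k)}$ is admissible of order $k+1$, with leading coefficient $e_{k+1}\in\mathcal E_{k+1/2}$. Define
$$\chi_k(x)=\int_1^\infty\big(1-\tau(tx)\big)\,e_{k+1}(tx)\,t^{-k-1}\,dt.$$
Since $|1-\tau|\le C\sqrt\gamma$, we have $\chi_k\in\mathcal E_k$. Also $x\chi_k'-k\chi_k=-(1-\tau)e_{k+1}$. So $\mathcal LR^{(k+1)}$ is admissible of order $k+2$.

Taking $M=K+1$ and using $\sqrt\gamma\,e^{-c\gamma}\le C\sqrt\ell$ gives (15). ∎

## 5. Stability

We first compute the renewal sequence of the weights $p_j$. Define $\rho_i$ by
$$\Big(1-\sum_jp_jt^j\Big)^{-1}=\sum_{i\ge0}(1-\tau+\rho_i)\,t^i.$$
Then $\rho_0=\tau$. For $i\ge1$, Lagrange's formula $[q^i]T^m=\frac mi\frac{i^{i-m}}{(i-m)!}$ gives
$$1-\tau+\rho_i=e^{-i\tau}\sum_{k=0}^{i}\Big(1-\frac ki\Big)\frac{(i\tau)^k}{k!}.$$
The same expression summed over all $k\ge0$ equals $1-\tau$. Since $|\tau|<1$ in $\Sigma$, a telescoping sum yields
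$$|\rho_i|\le|\tau e^{-\tau}|^i\sum_{k>i}\Big(\frac ki-1\Big)\frac{i^k}{k!}=e^{-i\operatorname{Re}f}\,\frac{i^ie^{-i}}{i!}.$$
Therefore
$$|\rho_i|\le(i+1)^{-1/2}e^{-ci\ell}\qquad(i\ge0).\tag{16}$$

**Lemma 4.** *There are constants $G_*\ge1$ and $C$ with the following property. Let $z\in\Sigma$, $d\ge3$ and $G_d\ge G_*$. Suppose that $|Y_n|\le M$ for $d/4\le n\le d$, and that $|(\mathcal LY)_n|\le\eta\sqrt{\ell_n}$ for $\max(3,d/2)\le n\le d$. Then*
$$|Y_d-Y_{d-k}|\le C(MG_d^{-2}+\eta)\qquad(0\le k\le\lceil1/\ell_d\rceil).$$

*Proof.* Evaluate $\gamma,\ell,\tau,p_j,\rho_i$ at $dz$.

If $\gamma\ge d$, then $\ell=1$ and $\gamma\ge\sqrt{G_d}$. Lemma 2 gives $|Y_d-Y_{d-1}|\le\eta+CMe^{-c\gamma}$, which suffices.

So assume $\gamma<d$. Then $d\ge d\ell\ge\sqrt{G_d}$. Let $\delta\le\frac14$ be a small constant to be chosen, and put $m=\lfloor(1-\delta)d\rfloor$. Until $\delta$ is chosen, constants do not depend on it.

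*Freezing the coefficients.* At any point of $\Sigma$,
$$|x\partial_xp_j|=\big|p_j\,xu'\,(1-j(1-\tau))\big|\le Cj^{-3/2}(\sqrt\ell+j\ell)e^{-cj\ell}.$$
For $|x|\le1$ this holds because $xu'$ and $1-\tau$ are $O(\sqrt\ell)$. For $|x|\ge1$, the factor $xu'$ is absorbed by $\tau$ if $j=1$, and by $e^{-cj\gamma}$ if $j\ge2$.

Combine this with Lemma 2 for $K=1$. For a small constant $b>0$ and all $m<n\le d$, we get
$$\sum_j|P_{n,j}-p_j|\,e^{bj\ell}\le C\sqrt\ell\,\Big(\delta+\frac1{d\ell}\Big).\tag{17}$$
We take $b$ so small that also $|p_j|\le Cj^{-3/2}e^{-2bj\ell}$ and (16) holds with $c=2b$.

*The frozen equation.* Put $X_n=Y_n-Y_d$ for $d/4\le n\le d$, and $X_n=0$ for all integers $n<d/4$. Let
$$\Omega=\max_{n\le d}e^{-b\ell(d-n)}|X_n|,\qquad\Theta=\Big(\delta+\frac1{d\ell}\Big)\Omega+MG_d^{-2}+\eta .$$
For $m<n\le d$ we have
$$X_n=\sum_{j<n-m}p_jX_{n-j}+I_n+J_n,$$
where
$$I_n=\sum_j(P_{n,j}-p_j)X_{n-j}-Y_d(\mathcal L1)_n+(\mathcal LY)_n,\qquad J_n=\sum_{j\ge n-m}p_jX_{n-j}.$$
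By (17), by (15) with $K=1$, and by the bound on $p_j$,
$$|I_n|\le C\sqrt\ell\,\Theta\,e^{b\ell(d-n)},\qquad|J_n|\le CM(n-m)^{-1/2}e^{-2b\ell(n-m)}.$$

The solution of the frozen equation is $X_n=\sum_{0\le i<n-m}(1-\tau+\rho_i)(I+J)_{n-i}$. Subtracting the same formula for $X_d=0$ gives
$$X_n=V_n-V_d-(1-\tau)\sum_{n<n'\le d}(I+J)_{n'},\qquad V_n=\sum_{0\le i<n-m}\rho_i(I+J)_{n-i}.$$

Now use (16), the bound $|1-\tau|\le C\sqrt\ell$, and the elementary estimates
$$\sum_{i\ge0}\frac{e^{-b\ell i}}{\sqrt{i+1}}\le\frac C{\sqrt\ell},\qquad\sum_{0\le i<k}\frac1{\sqrt{(i+1)(k-i)}}\le C,\qquad\ell\sum_{0\le i<k}e^{b\ell i}\le Ce^{b\ell k}.$$
They give
$$|X_n|\le C\Theta e^{b\ell(d-n)}+CMe^{-b\ell(n-m)}\qquad(m<n\le d).$$
For $n\le m$ we simply use $|X_n|\le2M$. Consequently
$$\Omega\le C\Big(\delta+\frac1{d\ell}\Big)\Omega+C(MG_d^{-2}+\eta)+CMe^{-b\delta d\ell}.$$
Choose $\delta$ small and then $G_*$ large, so that the coefficient of $\Omega$ on the right is at most $\frac12$. Since $d\ell\ge\sqrt{G_d}$, we obtain $\Omega\le C(MG_d^{-2}+\eta)$. The lemma follows, because $\lceil1/\ell\rceil\le2/\ell\le d/2$. ∎

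We can pass from $d$ down to any $n\ge\max(2,d/2)$ in at most $G_d+1$ steps of the kind allowed by Lemma 4. This gives the following consequence.

*Suppose that $G_d\ge32G_*$, that $|Y_n|\le M$ on $[d/8,d]$, and that $|(\mathcal LY)_n|\le\eta\sqrt{\ell_n}$ for all $n\ge3$ in $[d/4,d]$. Then*
$$|Y_d-Y_n|\le C_*\big(M/G_d+\eta G_d\big)\qquad(\max(2,d/2)\le n\le d).\tag{18}$$

## 6. Proof of Theorem B

Fix a closed subsector of $\Sigma$ and put $\Gamma=\max(8^5,\,32G_*,\,64C_*)$.

**Step 1: initial values.** By Lemma 1 and (11),
$$|R_n|\le CG_n^{-1/2}\qquad\text{if }G_n\le\Gamma.\tag{19}$$
By (9) and the values $a_1=1$, $a_2=w(z)$,
$$R_n=1+O(e^{-cG_n})\qquad\text{if }n\le2\text{ and }G_n\ge1.\tag{20}$$

**Step 2: boundedness and convergence.** Let $n_1$ be the least integer $n_1\ge2$ with $G_{n_1+1}\ge\Gamma$. Then $G_{n_1}\ge\Gamma/32$. Put
$$M_k=\max\{|R_n|:\ n\le2^kn_1,\ G_n\ge1\}.$$
By (19) and (20), $M_0\le C$.

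Let $2^kn_1<d\le2^{k+1}n_1$. Then $G_d\ge\max(\Gamma,4^k\Gamma/32)$, and $G_n\ge1$ for all $n\ge d/8$. Apply (18) with $Y=R$, $\eta=0$ and $n=2^kn_1$. This gives
$$M_{k+1}\le M_k+\tfrac12\,4^{-k}M_{k+1}.$$
Hence $|R_n|\le C$ whenever $G_n\ge1$.

Summing (18) over dyadic intervals now gives $|R_{d'}-R_d|\le C/G_d$ for $d'\ge d\ge2$ and $G_d\ge\Gamma$. So $R_d$ converges locally uniformly to a holomorphic function $R_\infty$ on $\Sigma$.

**Step 3: the limit is $1$.** Fix a real $z>0$, and put
$$F_d=\frac{(2z)^{2d-2}a_d}{d^2}=\sum_gH_{g,d}\frac{(2z)^r}{r!}.$$
Frobenius's formula (see [O]) states that $\exp\sum F_dq^d=1+\sum Z_dq^d$, where
$$Z_d=\sum_{\nu\vdash d}\Big(\frac{\dim\nu}{d!}\Big)^2e^{2z\operatorname{cont}(\nu)}$$
and $\operatorname{cont}(\nu)$ is the sum of the contents of $\nu$. The partition $(d)$ contributes $Z_d^0=e^{zd(d-1)}/d!^2$.

For the partitions with $\nu_1=d-j$ we use the standard bounds (cf. [DS])
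$$\operatorname{cont}(\nu)\le\sum_i\binom{\nu_i}2\le\binom d2-\frac{jd}2,\qquad\sum_{\nu_1=d-j}(\dim\nu)^2\le\binom dj^2j!\le d^{2j}.$$
They give $1\le Z_d/Z_d^0\le\sum_{0\le j<d}(d^2e^{-zd})^j\to1$.

Next, $dZ_d=dF_d+\sum_{k<d}kF_kZ_{d-k}$, and all terms are nonnegative. Hence
$$0\le Z_d-F_d\le\sum_{k=1}^{d-1}Z_kZ_{d-k}\le C_z\,Z_d^0\sum_{k=1}^{d-1}\binom dk^2e^{-2zk(d-k)}=o(Z_d^0).$$
So $F_d\sim Z_d^0$. By (9), also $(2z)^{2d-2}W_d/d^2\sim Z_d^0$. Thus $R_\infty=1$ on the positive axis, and therefore on all of $\Sigma$.

**Step 4: all orders.** Let $Y=R-R^{(K)}$. Then $Y_n\to0$ as $n\to\infty$, and $\mathcal LY$ satisfies the bound (15). If $n\le2$ or $G_n\le\Gamma$, the desired estimate $|Y_n|\le CG_n^{-K}$ follows from (19), (20) and $\chi_k\in\mathcal E_k$.

Suppose that $|Y_n|\le CG_n^{-m}$ whenever $G_n\ge1$, where $0\le m<K$. By Step 2 this is true for $m=0$. For $d\ge2$ with $G_d\ge\Gamma$, (18) gives
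$$|Y_d|\le\sum_{i\ge1}|Y_{2^id}-Y_{2^{i-1}d}|\le C\sum_{i\ge1}\big(G_{2^id}^{-m-1}+G_{2^id}^{-K}\big)\le CG_d^{-m-1}.$$
After $K$ such steps, Theorem B is proved. ∎

## 7. Proof of Theorem A

On the circle $|z|=\xi/d$ we have $G_d=d\gamma(\xi)\asymp(d-1)\Psi(\xi)\asymp g$. Since $a_d$ is even, Cauchy's formula and (9) give
$$\frac{H_{g,d}}{\mathcal M_{g,d}}=\sqrt{\frac{(d-1)v(\xi)}{2\pi}}\int_{-\pi/2}^{\pi/2}\frac{a_d(\xi e^{i\psi}/d)}{W_d(\xi/d)}\,e^{-2ig\psi}\,d\psi .\tag{21}$$
Here $(d-1)v(\xi)\asymp g$.

**The phase.** Define
$$\varphi_\xi(\psi)=2i\psi-\frac2{\mu(\xi)}\big(\Psi(\xi e^{i\psi})-\Psi(\xi)\big).$$
On the complex disc $|\psi|\le\psi_0/2$, these functions are holomorphic and bounded uniformly in $\xi>0$. They satisfy
$$\varphi_\xi(0)=\varphi_\xi'(0)=0,\qquad\varphi_\xi''(0)=2v(\xi)/\mu(\xi)\asymp1.$$
So there is $\psi_1\in(0,\psi_0/4)$, independent of $\xi$, such that $\operatorname{Re}\varphi_\xi(\psi)\ge c\psi^2$ on $[-\psi_1,\psi_1]$.

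**The arcs $\psi_1\le|\psi|\le\pi/2$.** For $t>0$ consider the ratio $\log|w(te^{i\psi})|/u(t)$. It has the following properties on these arcs.

* It is upper semicontinuous in $(t,\psi)$.
* It is strictly less than $1$, since all even Taylor coefficients of $w$ are positive.
* It tends uniformly to $\cos2\psi$ as $t\to0$.
* It is at most $\cos\psi+o(1)$ as $t\to\infty$, because $|w(x)|\le e^{2|\operatorname{Re}x|}$.

Hence it is bounded above by some $\theta\in(0,1)$. Apply Lemma 1 with $\alpha\in(\theta,1)$. By (11), the integrand of (21) on these arcs is at most
$$\frac{C}{\sqrt{d\,\ell(\xi)}}\,e^{-(1-\alpha)(d-1)\Psi(\xi)}\le Ce^{-cg}.$$
Here we used $d\,\ell(\xi)=\min(G_d,d)\ge c$. These arcs are therefore negligible to all orders.

**The arc $|\psi|\le\psi_1$.** By Theorem B and (10), the integrand equals
$$e^{-g\varphi_\xi(\psi)}\,\frac{B(\xi e^{i\psi})}{B(\xi)}\Big(1+\sum_{k=1}^{K-1}\chi_k(\xi e^{i\psi})\,d^{-k}+O(g^{-K})\Big).$$
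The quotient of the $B$'s is uniformly bounded on the disc $|\psi|\le\psi_0/2$.

We have $1/d=t/(1+t)$, where $t=\mu(\xi)/(2g)\in(0,1]$. Expand $d^{-k}$ in powers of $t$, with remainder $O(t^K)$. For $m\ge k$, the product $\chi_k(\xi e^{i\psi})\mu(\xi)^m$ is $O(\gamma^{m-k}e^{-c\gamma})=O(1)$. So the integrand is
$$e^{-g\varphi_\xi(\psi)}\Big(\sum_{k=0}^{K-1}b_k(\xi,\psi)\,g^{-k}+O(g^{-K})\Big).$$
The functions $b_k$ do not depend on $g$, $d$ or $K$. They are analytic in $\xi$, holomorphic and uniformly bounded on the disc, and $b_0(\xi,0)=1$.

Laplace's method now applies uniformly in $\xi$. Discard the range $|\psi|>g^{-2/5}$, substitute $\psi=s/\sqrt g$, expand, and integrate against $e^{-\varphi_\xi''(0)s^2/2}$. The odd powers of $g^{-1/2}$ multiply odd polynomials in $s$, so they drop out. The integral equals
$$\sqrt{\frac{2\pi}{g\varphi_\xi''(0)}}\Big(1+\sum_{k=1}^{K-1}E_k(\xi)g^{-k}+O(g^{-K})\Big).$$
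Each $E_k$ is a polynomial in $1/\varphi_\xi''(0)$ and finitely many Taylor coefficients of $\varphi_\xi$ and the $b_i$. It is therefore bounded and analytic in $\xi$. It is real by conjugation symmetry.

Since $g\varphi_\xi''(0)=(d-1)v(\xi)$, substituting in (21) proves Theorem A. ∎

## 8. Proof of the Corollary

By Stirling's formula, with all functions evaluated at $\xi$,
$$\frac{\mathcal M_{g,d}}{r!}=\frac{d^{2g-3}e^d}{\sigma_d^2}\;\xi\sqrt{\frac{2\tau(1-\tau)}{\pi^3(d-1)v}}\;\exp\big(d\Psi-2g\log2\xi\big).\tag{22}$$

**(a)** We have $\xi-\zeta=O(1/d)$, and the function $d\Psi(x)-2g\log2x$ is stationary at $\zeta$. So replacing $\xi$ by $\zeta$ in (22) costs a factor $1+O(1/d)$. It remains to note that $e^{1+\Psi}=e^{2-\kappa}/\tau$.

**(b)** Let $\xi_0=r/(d-1)$, which tends to infinity. The equation $\kappa(\xi)+\tau(\xi)=\xi_0$ gives $\xi=\xi_0+O(\xi_0^2e^{-2\xi_0})$. Also $B(\xi)\to1$ and $(d-1)v(\xi)\sim r$.

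Write $(2\sinh x)^2e^{-\kappa(x)}=e^{x-\varepsilon(x)}$, so that $\varepsilon(x)\sim2xe^{-2x}$. Then
$$\mathcal M_{g,d}\sim\frac2{d!^2}\,\frac{r!}{\sqrt{2\pi r}}\Big(\frac d2\Big)^r\exp\big((d-1)\xi-r\log\xi-(d-1)\varepsilon(\xi)\big).$$
The function $(d-1)x-r\log x$ is stationary at $\xi_0$. So the exponent equals $r-r\log\xi_0-(2+o(1))\,re^{-2\xi_0}$. Stirling's formula for $r!$ finishes the proof.

**(c)** Near $0$,
$$\Psi(x)=\frac{x^4}{90}-\frac{4x^6}{2835}+O(x^8).$$
Put $\xi_0^4=45g/(d-1)$. Then $\xi=\xi_0(1+O(\xi_0^2))$, $1-\tau(\xi)\sim\xi_0^2/3$ and $(d-1)v(\xi)\sim8g$.

The function $(d-1)\Psi(x)-2g\log2x$ is stationary at $\xi$. Replacing $\xi$ by $\xi_0$ therefore changes it by $O(g\xi_0^4)=o(1)$. Hence
$$d\Psi(\xi)-2g\log2\xi=\frac g2-\frac g2\log\frac{720g}d-\frac{4\sqrt5}{21}\frac{g^{3/2}}{d^{1/2}}+o(1).$$
Substituting in (22) gives the claim. ∎
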